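\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\hgt}[1]{\|#1\|_{\max}}
\newcommand{\av}[1]{\|#1\|_{\mathrm{av}}}

\title{Average Correlation and a Memory Lower Bound\\ for Multi-Pass Quantum Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that small average correlation, the property behind the statistical query lower bounds of Feldman, Grigorescu, Reyzin, Vempala and Xiao, forces quadratic memory on quantum algorithms that make many passes over their samples. Consider any search problem whose input distributions have likelihood ratio at most $2$ and average correlation at most $2^{-n}$ relative to a reference distribution, and in which each solution is valid for an exponentially small fraction of the inputs. An algorithm that solves it with $q$ passes over $\mathrm{poly}(n)$ classical samples needs $\Omega(n^2/q)$ qubits. With $n^{2-\alpha}/q$ qubits, for a constant $0<\alpha<1$, it needs $2^{\Omega(n^\alpha\log n)}$ samples. The algorithm may leave quantum notes beside the samples, and in that model the memory bound is optimal for every $q\le n$.

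The theorem applies to every concept class of statistical query dimension $2^{\Omega(n)}$ and to every two-source extractor with parameters $\Omega(n)$. For this range of problems, earlier bounds gave $\Omega(n)$ qubits for one pass, or treated classical algorithms with $o(\log\log n)$ passes.
\end{abstract}

\section{Introduction}

Our subject is the memory needed to identify an unknown distribution from a stream of independent samples. Steinhardt, Valiant and Wager \cite{SVW} conjectured, and Raz \cite{Raz16} proved, that a classical algorithm for learning an $n$-bit parity needs $\Omega(n^2)$ bits of memory or exponentially many samples. The phenomenon does not depend on linear algebra. It holds for every large class of nearly uncorrelated concepts \cite{Raz17,GRT18}.

These theorems assume that the memory is classical and that each sample is seen once. Here we remove both assumptions at the same time, for the same general kind of problem. Such an extension is not automatic, since quantum memory gives exponential savings for some tasks on streams of random classical data \cite{Zhao,BDJ}.

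The starting point is the statistical query (SQ) framework of Feldman, Grigorescu, Reyzin, Vempala and Xiao \cite{FGRVX}. They compare all input distributions with one reference distribution, and bound what a query can reveal by the \emph{average correlation} of the inputs. Their argument expands a squared sum and bounds each term by the absolute value of a pairwise correlation. It therefore survives when the coefficients in the sum are operators that do not commute. This operator version is our only use of the correlation hypothesis.

\smallskip\noindent{\bf Quantum memory.}
Liu, Raz and Zhan \cite{LRZ} considered one-pass algorithms for problems given by a two-source extractor. When the extractor parameters are $\Omega(n)$, they proved that an algorithm needs $\Omega(n^2)$ classical bits, or $\Omega(n)$ qubits, or $2^{\Omega(n)}$ samples. They asked whether this theorem is tight. It leaves open that some such problem can be solved with $O(n)$ qubits and polynomially many samples. They also identified a main obstacle: the classical proofs discard secrets whose posterior probability has become too large, and doing this to a quantum state can damage the rest of the state.

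\smallskip\noindent{\bf Multiple passes.}
For classical algorithms, Dagan and Shamir \cite{DS} proved polynomial sample bounds. Garg, Raz and Tal \cite{GRT19} showed that two passes require $\Omega(n^{1.5})$ bits or $2^{\Omega(\sqrt n)}$ samples. Lyu, Tal, Wu and Yang \cite{LTWY} showed that $q$ passes require $n^2/c_q$ bits or $\exp(n/c_q)$ samples, where $c_q=O(100^{3^q})$. Their bound becomes trivial once $q$ is of order $\log\log n$.

\smallskip
We show that for every problem of this kind, a quantum algorithm with polynomially many samples, $q$ passes and $s$ qubits must have $qs=\Omega(n^2)$. There is no restriction on $q$. This establishes the quadratic memory requirement for learning from polynomially many samples. We fall short of the classical theorems in one respect. When $qs=o(n^2)$ our sample bound is superpolynomial, and it grows to $2^{\Omega(n/\log n)}$ at $qs=O(n\log n)$, but it is not $2^{\Omega(n)}$.

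Section~\ref{sec:defs} defines the model and states the results. Section~\ref{sec:lb} proves the general lower bound. Sections~\ref{sec:parity} and~\ref{sec:classes} apply it.

\section{Definitions and Overview}\label{sec:defs}

Logarithms are in base $2$. All sets are finite and all Hilbert spaces have finite dimension. We write $\|\cdot\|$ for the norm of a vector or the operator norm, $\|\cdot\|_k$ for the Schatten norm, and $\preceq$ for the positive semidefinite order.

\subsection{Problems over Distributions}

A \emph{search problem} consists of a family $\D=(D_x)_{x\in X}$ of distributions over a domain $Z$, and a set $\Z(x)$ of valid solutions for each $x$. The index $x$ is uniformly random, and $\E_x$ always refers to this distribution. The algorithm gets independent samples from $D_x$ and must output a member of $\Z(x)$. The problem has \emph{solution set bound} $\eta$ if each solution is valid for at most an $\eta$ fraction of the indices.

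\begin{definition}[\cite{FGRVX}]
Let $D$ be a reference distribution of full support on $Z$, and let $\hat D_x=D_x/D-1$. The \textbf{average correlation} of $\D$ relative to $D$ is
\[
\rho(\D,D)=\E_{x,x'}\big|\la \hat D_x,\hat D_{x'}\ra_D\big|,\qquad\text{where }\la f,g\ra_D=\E_{z\sim D}[f(z)g(z)].
\]
\end{definition}

The statistical dimension of \cite{FGRVX} asks for small average correlation in every large subfamily. We need it only for the whole family. We also assume that $D_x\le 2D$ pointwise, so that $|\hat D_x|\le1$. This holds whenever a sample is a point from a fixed distribution with a binary label, and $D$ makes the label uniform.

\subsection{Multi-Pass Quantum Algorithms}

\begin{definition}
A \textbf{$(q,s,t)$-algorithm} has a memory $M$ of $s\ge1$ qubits. Each position $j\in\{1,\dots,t\}$ holds a classical sample $z_j$ and a quantum register $N_j$ of any size, its \emph{notes}. All registers start in $|0\ra$. In each pass $p=1,\dots,q$ the algorithm visits $j=1,\dots,t$ in order. At position $j$ it applies to $M\otimes N_j$ an arbitrary quantum channel determined by $(p,j,z_j)$. The output is the outcome of an arbitrary final measurement of $M$.
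\end{definition}

There is no limit on computation time or on the workspace used within a step. The usual streaming model is the case without notes. Classical memory counts as part of $M$.

\subsection{The Lower Bound}

\begin{theorem}\label{thm:main}
Let $c=10^{-4}$, $n\ge2$ and $2\log n\le r\le cn$. Consider a search problem with solution set bound $\eta$ and a reference distribution $D$ such that $D_x\le2D$ for all $x$ and $\rho(\D,D)\le2^{-n}$. If
\[
qs\le rn\qquad\text{and}\qquad t\le\lfloor r/\log n\rfloor^{\lfloor cn/r\rfloor},
\]
then every $(q,s,t)$-algorithm succeeds with probability at most $2^{n/50}\eta+2^{-n/6}$.
\end{theorem}

\begin{corollary}\label{cor:main}
Consider problems as in Theorem~\ref{thm:main} with $\eta\le2^{-n/4}$ and $n\to\infty$. Every $(q,s,t)$-algorithm with success probability at least $2^{-n/7}$ satisfies the following.
\begin{enumerate}
\item If $t\le n^C$ for a fixed integer $C\ge1$, then $qs>cn^2/(2C)$.
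\item If $qs\le n^{2-\alpha}$ for a fixed $0<\alpha<1$, then $t\ge2^{\Omega(n^\alpha\log n)}$.
\item If $qs\le Cn\log n$ for a fixed $C\ge2$, then $t\ge2^{\Omega(n/\log n)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $r=cn/(2C)$, $r=n^{1-\alpha}$ and $r=C\log n$, respectively. In the first case $\lfloor r/\log n\rfloor\ge\sqrt n$ for large $n$.
\end{proof}

The proof approximates the final state on input $D_x$ by a state that is dominated by a moderate multiple of the final state on input $D$. It has four parts.

First, we measure the progress of the algorithm towards a fixed operator-valued test by a norm of order $n/4$. Average correlation implies that one sample barely increases this norm, as long as the state is dominated.

Second, a sample can double the domination constant, so the state has to be truncated. Classically, truncation never increases the progress measure. We have no such guarantee for quantum states. We construct a truncation that has two weaker guarantees at once: it changes every test by a small additive amount, and it increases no test by more than a factor $n^3$.

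Third, either guarantee used alone would let the errors grow exponentially in $t$. We therefore truncate on a hierarchy of time scales. Each scale uses the multiplicative guarantee for its own truncations, and the additive guarantee for those of the shorter scales.

Fourth, we apply this one-pass analysis to each interval of the stream, running its passes side by side. At any moment the state of the algorithm is assembled from a prefix and a suffix. We move positions from the suffix to the prefix one at a time, and the errors only add.

High moments as a progress measure, combined with truncation, are due to Raz \cite{Raz17}; see also \cite{GRT18}. Running passes side by side appears in \cite{GRT19,LTWY}. Our truncation uses the minimax theorem in the manner of the quantum substate theorem \cite{JRS,ABJT}. The fourth part is a hybrid argument in the style of \cite{BBBV}, written with the Choi representation of quantum networks \cite{CDP}.

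\subsection{Applications to Learning}

A class of $\{-1,1\}$-valued functions has \emph{SQ dimension} at least $d$ over a distribution $P$ if it contains $f_1,\dots,f_d$ with $|\la f_i,f_j\ra_P|\le1/d$ for $i\ne j$ \cite{BFJKMR}.

\begin{theorem}\label{thm:sq}
Let a class have SQ dimension at least $d$ over $P$. Suppose that for every target in the class, a $(q,s,t)$-algorithm outputs with probability at least $2/3$ a hypothesis of error at most $(1-d^{-1/4})/2$ over $P$. If $t=\mathrm{poly}(\log d)$, then $qs=\Omega(\log^2d)$.
\end{theorem}

Parities show that neither the quadratic growth nor the dependence on $q$ can be improved in our model.

\begin{theorem}\label{thm:parity}
For $1\le q\le n$ and $2n\le t\le\mathrm{poly}(n)$, the least $s$ for which a $(q,s,t)$-algorithm learns $n$-bit parities from uniform examples with probability $2/3$ is $\Theta(n^2/q)$.
\end{theorem}

The upper bound uses notes. Without notes we claim tightness only for constant $q$.

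\section{Lower Bounds from Average Correlation}\label{sec:lb}

Throughout this section the hypotheses of Theorem~\ref{thm:main} are in force. Put
\[
k=\lfloor n/4\rfloor,\quad \eps=2^{-n/8},\quad R=2^{25r},\quad b=\lfloor r/\log n\rfloor,\quad L=\lfloor cn/r\rfloor,\quad \Lambda=R^L .
\]
The hypotheses imply that $n>10^5$, $b\ge2$, $L\ge1$, and
\begin{equation}\label{eq:par}
\max\{n^{50},\,n^{3b},\,1+2b^2,\,q\}\le R\le\Lambda,\qquad t\le b^L\le\Lambda\le2^{n/400}.
\end{equation}
We use four standard facts.
\begin{itemize}
\item \emph{Data processing} \cite{Beigi,FL}. For $\omega\succeq0$, $\tau\succ0$ and $k>1$, the quantity $\Tr(\tau^{\frac{1-k}{2k}}\omega\tau^{\frac{1-k}{2k}})^k$ does not increase when the same channel is applied to $\omega$ and $\tau$.
\item \emph{The Lieb--Thirring inequality} \cite{LT}. For $C,Y\succeq0$ and an integer $k\ge1$, $\Tr(CYC)^k\le\Tr(C^kY^kC^k)$.
\item \emph{Pinching}. If orthogonal projections $Q_1,\dots,Q_v$ sum to $I$ and $Y\succeq0$, then $Y\preceq v\sum_gQ_gYQ_g$ \cite{Hayashi} and $\|\sum_gQ_gYQ_g\|_k\le\|Y\|_k$. Both hold because $\sum_gQ_gYQ_g$ is an average of $v$ unitary conjugates of $Y$, one of which is $Y$.
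\item \emph{Minimax} \cite{Sion}. For a continuous function on a product of compact convex sets, convex in the first argument and concave in the second, $\min\max=\max\min$.
\end{itemize}

\subsection{Norms Relative to a Reference State}

A \emph{reference state} is a density operator $\sigma$ on a space $\cH$ with $\dim\cH\le2^{2rn}$ and $\sigma\succeq2^{-3rn}I$. For an operator $S$ on $\cH\otimes\cH$ let
\[
\|S\|_\sigma=(\dim\cH)^{-1/k}\,\big\|\sigma^{\frac1{2k}}S\sigma^{\frac1{2k}}\big\|_k ,
\]
where $\sigma$ acts on the first factor. Since $\Tr\sigma=1$ and $k\ge n/5$, every $S\succeq0$ satisfies
\begin{equation}\label{eq:equiv}
\|S\|_\sigma\le\|S\|\le 2^{5rn/k}\|S\|_\sigma\le R\|S\|_\sigma .
\end{equation}

A \emph{family} $\psi=(\psi_x)_{x\in X}$ is a list of vectors in $\cH\otimes\cE$, for some environment $\cE$. The vectors need not be normalized. Their likelihood operators are
\[
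T_x=\sigma^{-1/2}\big(\Tr_\cE|\psi_x\ra\la\psi_x|\big)\sigma^{-1/2}.
\]
A \emph{test} $W=(W_x)_{x\in X}$ is a list of positive semidefinite operators on a second copy of $\cH$. We write $|W|_1=\|\E_xW_x\|$ and $|W|_\infty=\max_x\|W_x\|$.

\begin{definition}
The \textbf{height} of $\psi$, its \textbf{average size}, and its \textbf{progress} towards $W$ are
\[
\hgt\psi=\max_x\|T_x\|^{1/2},\qquad \av\psi=\big\|\E_xT_x\big\|^{1/2},\qquad \|\psi\|_W=\big\|\E_x[T_x\otimes W_x]\big\|_\sigma^{1/2}.
\]
\end{definition}

By duality, each of these is a supremum of square roots of positive semidefinite quadratic forms in $\psi$. Each is therefore a seminorm. Writing $I$ for the test with all $W_x=I$, we get from \eqref{eq:equiv} that
\begin{equation}\label{eq:basic}
\|\psi\|_W\le\hgt\psi\,|W|_1^{1/2},\qquad
\|\psi\|_W\le\av\psi\,|W|_\infty^{1/2},\qquad
\av\psi\le\sqrt R\,\|\psi\|_I .
\end{equation}

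A \emph{step} $V$ from a reference state $\sigma$ to a reference state $\sigma'$ is given by channels $(\Phi_z)_{z\in Z}$ on $\cH$ with $\sigma'=\E_{z\sim D}\Phi_z(\sigma)$, and by isometries $V_x:\cH\to\cH\otimes\cE'$ that dilate the channels $\E_{z\sim D_x}\Phi_z$. It maps $\psi$ to the family $V\psi=(V_x\psi_x)_x$, whose norms are taken relative to $\sigma'$.

The theorem rests on the next two lemmas, which are proved in Sections~\ref{sec:step}--\ref{sec:schedule}.

\begin{lemma}\label{lem:step}
For every step $V$, family $\psi$ and test $W$,
\[
\|V\psi\|_W\le\|\psi\|_W+2\eps\,\hgt\psi\,|W|_\infty^{1/2}.
\]
\end{lemma}

\begin{lemma}\label{lem:approx}
Let $t'<b^L$, and let $V_j$ be a step from $\sigma_{j-1}$ to $\sigma_j$ for $1\le j\le t'$. If $\hgt{\psi^0}\le2$, then there are families $\psi^1,\dots,\psi^{t'}$ with
\[
\hgt{\psi^j}\le H:=2\Lambda^2,\qquad \av{\psi^j-V_j\psi^{j-1}}\le\kappa:=4\eps\Lambda^7 .
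\]
\end{lemma}

\subsection{Lower Bounds for Multi-Pass Algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first modify the algorithm. Independently with probability $2^{-n}$, each position is marked in its notes as broken. A broken position replaces $M$ by the maximally mixed state in every pass. This changes the success probability by at most $t2^{-n}$.

Next we purify. Position $j$ gets a space $\cE_j$ that contains its notes, ancillas for all passes, and a sample register in the state $\sum_z\sqrt{D_x(z)}|z\ra$. The action of position $j$ in pass $p$ becomes a unitary $U_{p,j}$ on $M\otimes\cE_j$. It is controlled by the sample register and does not depend on $x$.

\smallskip\noindent\emph{Blocks.}
Let $B^{j,p}_x:M^{\otimes p}\to M^{\otimes p}\otimes\cE_j$ be the isometry that prepares the initial state of $\cE_j$ and then, for $l=1,\dots,p$ in order, applies $U_{l,j}$ to $\cE_j$ and the $l$th copy of $M$. For an interval put
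\[
B_x^{[i,j],p}=B_x^{j,p}\cdots B_x^{i,p}.
\]
The block of an empty interval is the identity. The \emph{reference block} is defined in the same way with $D$ in place of $D_x$.

We identify a linear map $F:M^{\otimes p}\to M^{\otimes p}\otimes\cE$ with its Choi vector, the result of applying $F$ to half of a maximally entangled unit vector. This is a linear bijection onto $\cH\otimes\cE$, where $\cH=M^{\otimes2p}$. A list of maps $(F_x)_x$ of the same shape as a block is thus a family. We take its norms relative to the reduced state $\sigma$ on $\cH$ of the corresponding reference block.

If the interval is nonempty, its last position may be broken, so $\sigma\succeq2^{-n-2ps}I$. Hence $\sigma$ is a reference state. The operation $F\mapsto B^{j,p}F$ is a step, and $\hgt{B^{j,p}}\le\sqrt2$ because $D_x\le2D$. The order on Choi operators is the order of completely positive maps, and composition preserves it. So for any family $G$ on an interval starting at $i+1$,
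\begin{equation}\label{eq:comp}
\hgt{GB^{i,p}}\le\sqrt2\,\hgt G,\qquad \av{GB^{i,p}}\le\sqrt2\,\av G .
\end{equation}

For each $i$ and each $p\ge1$, apply Lemma~\ref{lem:approx} starting from $F^{[i,i],p}=B^{i,p}$. We obtain families with
\begin{equation}\label{eq:right}
\hgt{F^{[i,j],p}}\le H,\qquad \av{F^{[i,j],p}-B^{j,p}F^{[i,j-1],p}}\le\kappa .
\end{equation}
If the interval is empty or $p=0$, let $F$ be the true block. Its reduced state equals that of the reference block, and we assign it height $1$.

\smallskip\noindent\emph{Removing the first position of a block.}
We claim that
\begin{equation}\label{eq:left}
\av{F^{[i,j],p}-F^{[i+1,j],p}B^{i,p}}\le\kappa':=24\eps\Lambda^9 .
\end{equation}
Fix $i$ and $p$, and call the difference $\Delta^j$. It is zero if $p=0$ or $j=i$. Otherwise
\[
\Delta^j=B^{j,p}\Delta^{j-1}+K_1-K_2B^{i,p},
\]
where $K_1$ and $K_2$ are the differences in \eqref{eq:right} for $[i,j]$ and $[i+1,j]$. (For $j=i+1$ we have $K_2=0$.) By \eqref{eq:comp}, $\hgt{\Delta^{j-1}}\le3H$. Lemma~\ref{lem:step} with the test $I$, together with \eqref{eq:basic} and \eqref{eq:comp}, gives
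\[
\|\Delta^j\|_I\le\|\Delta^{j-1}\|_I+6\eps H+3\kappa\le\|\Delta^{j-1}\|_I+24\eps\Lambda^7 .
\]
Thus $\av{\Delta^j}\le\sqrt R\cdot t\cdot24\eps\Lambda^7\le\kappa'$, as claimed.

\smallskip\noindent\emph{Joining a prefix to a suffix.}
Let $F$ be a map for the interval $[1,j]$ with $p$ passes, and $G$ a map for $[j+1,t]$ with $p-1$ passes. We connect them as the algorithm does, leaving the last output of $F$ open:
\[
F\star G=\sum_{u,v}|u_p\ra\otimes\la u_1,\dots,u_p|F|0,v_1,\dots,v_{p-1}\ra\otimes\la v_1,\dots,v_{p-1}|G|u_1,\dots,u_{p-1}\ra .
\]
Here each $u_l$ and $v_l$ ranges over the standard basis of $M$. The result is a vector in $M\otimes\cE_1\otimes\dots\otimes\cE_t$. The definition gives two identities. For $F$ on $[1,j-1]$ and $G$ on $[j+1,t]$,
\begin{equation}\label{eq:move}
U_{p,j}\big(F\star(GB_x^{j,p-1})\big)=(B_x^{j,p}F)\star G ,
\end{equation}
since $B_x^{j,p}$ is $B_x^{j,p-1}$ followed by $U_{p,j}$ on the last copy of $M$. Also, for $F$ on $[1,t]$ with $p$ passes, $F\star\mathrm{Id}=\mathrm{Id}\star F$, where the identity blocks have $p-1$ and $p+1$ passes, respectively. By induction, joining the true blocks gives the true state after position $j$ of pass $p$. Joining the reference blocks gives the state on input $D$, which is a unit vector.

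The vector $F\star G$ is obtained from the tensor product of the two Choi vectors by a fixed linear map that does not act on the environments. Therefore $\|F\star G\|^2=\Tr(Y(\omega_F\otimes\omega_G))$, where $Y\succeq0$ is fixed and $\omega_F,\omega_G$ are the reduced Choi operators. The value is $1$ on the reference blocks. Bound one factor by its height and then average the other over $x$. This gives
\begin{equation}\label{eq:join}
\big(\E_x\|F_x\star G_x\|^2\big)^{1/2}\le\min\big\{\hgt F\av G,\ \av F\hgt G\big\}.
\end{equation}

\smallskip\noindent\emph{The hybrid argument.}
Measure distances between families of global states in the norm $(\E_x\|\cdot\|^2)^{1/2}$. Define
\[
\tilde\Psi^{p,j}=F^{[1,j],p}\star F^{[j+1,t],p-1}.
\]
Then $\tilde\Psi^{1,0}$ is the true initial state, and $\tilde\Psi^{p,t}=\tilde\Psi^{p+1,0}$. By \eqref{eq:left} and \eqref{eq:join}, $\tilde\Psi^{p,j-1}$ is within $H\kappa'$ of
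\[
F^{[1,j-1],p}\star\big(F^{[j+1,t],p-1}B^{j,p-1}\big).
\]
By \eqref{eq:move}, $U_{p,j}$ maps this to $(B^{j,p}F^{[1,j-1],p})\star F^{[j+1,t],p-1}$. By \eqref{eq:right} and \eqref{eq:join}, that is within $H\kappa$ of $\tilde\Psi^{p,j}$. Unitaries preserve distances. So the distance between the true final state $\Psi$ and $\tilde\Psi=\tilde\Psi^{q,t}$ is at most
\[
qtH(\kappa+\kappa')\le56\,\eps\Lambda^{13}\le56\cdot2^{-37n/400}\le2^{-n/11}.
\]

Let $(O_f)_f$ be the final measurement and let $O^x=\sum_{f\in\Z(x)}O_f$. Let $\tau$ be the final state of $M$ on input $D$. Since $\hgt{F^{[1,t],q}}\le H$, the reduced operator of $\tilde\Psi_x$ on $M$ is at most $H^2\tau$. Each $f$ is valid for at most an $\eta$ fraction of the indices, so
\[
\E_x\la\tilde\Psi_x|O^x|\tilde\Psi_x\ra\le H^2\,\E_x\Tr(O^x\tau)\le H^2\eta .
\]
The success probability of the original algorithm is therefore at most
\[
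\big(H\sqrt\eta+2^{-n/11}\big)^2+t2^{-n}\le8\Lambda^4\eta+2\cdot2^{-2n/11}+\Lambda2^{-n}\le2^{n/50}\eta+2^{-n/6}.\qedhere
\]
\end{proof}

\subsection{The Effect of One Sample}\label{sec:step}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $A_x=T_x\otimes W_x$ and $a=\hgt\psi^2|W|_\infty$, so that $0\preceq A_x\preceq aI$. We may assume that $a>0$. Put
\[
S_0=\E_xA_x,\qquad S=S_0+\eps^2aI,\qquad Y_z=\E_x[\hat D_x(z)A_x].
\]
As in \cite{FGRVX}, we expand the square and bound each term by a pairwise correlation:
\begin{equation}\label{eq:corr}
\Big\|\E_{z\sim D}Y_z^2\Big\|=\Big\|\E_{x,x'}\big[\la\hat D_x,\hat D_{x'}\ra_D\,A_xA_{x'}\big]\Big\|\le a^2\rho(\D,D)\le a^22^{-n}.
\end{equation}
Let $G_z=S^{-1/2}Y_zS^{-1/2}$. From $|\hat D_x|\le1$ we get $-S\preceq Y_z\preceq S$, so $\|G_z\|\le1$. From $\E_D\hat D_x=0$ we get $\E_DG_z=0$. From $S\succeq\eps^2aI$ and \eqref{eq:corr} we get $\E_DG_z^2\preceq\eps^{-4}2^{-n}I$. Since $(1+y)^k\le1+ky+2^ky^2$ for $|y|\le1$,
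\begin{equation}\label{eq:moment}
\E_{z\sim D}(I+G_z)^k\preceq(1+2^{k-n/2})I\preceq(1+\eps^2)I .
\end{equation}

Apply data processing to the block diagonal operators
\[
\omega=\bigoplus_zD(z)\,\sigma^{1/2}(S_0+Y_z)\sigma^{1/2},\qquad \tau=\bigoplus_zD(z)\,\sigma\otimes I,
\]
and to the channel that applies $\Phi_z$ to the first factor and discards $z$. Because $D(z)(1+\hat D_x(z))=D_x(z)$, the operator $\omega$ is positive semidefinite, and its image is $\E_x[\omega_x'\otimes W_x]$, where $\omega'_x$ is the reduced operator of $V_x\psi_x$. The image of $\tau$ is $\sigma'\otimes I$. Hence
\[
\|V\psi\|_W^{2k}\le\E_{z\sim D}\|S_0+Y_z\|_\sigma^k\le\E_{z\sim D}\big\|S^{1/2}(I+G_z)S^{1/2}\big\|_\sigma^k .
\]
Let $C=(S^{1/2}\sigma^{1/k}S^{1/2})^{1/2}$. By the polar decomposition of $\sigma^{\frac1{2k}}S^{1/2}$, the right side equals $\E_D\Tr(C(I+G_z)C)^k/\dim\cH$. The Lieb--Thirring inequality and \eqref{eq:moment} bound this by
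\[
(1+\eps^2)\Tr C^{2k}/\dim\cH=(1+\eps^2)\|S\|_\sigma^k .
\]
Finally, $\|S\|_\sigma\le\|\psi\|_W^2+\eps^2a$ and $\|\psi\|_W^2\le a$. Thus $\|V\psi\|_W^2\le\|\psi\|_W^2+3\eps^2a$, and the lemma follows by taking square roots.
\end{proof}

\subsection{Truncating a Quantum State}\label{sec:trunc}

For $A,J>0$, call a family $\psi$ \emph{$(A,J)$-spread} if
\[
\|\psi\|_W\le A|W|_1^{1/2}+J|W|_\infty^{1/2}\qquad\text{for every test }W.
\]
By \eqref{eq:basic}, the sum of a family of height $A$ and a family of average size $J$ is $(A,J)$-spread. The next lemma is a converse that loses a factor $R$. Its last conclusion loses much less than $R$, and we will need this.

\begin{lemma}\label{lem:trunc}
If $\psi$ is $(A,J)$-spread, then there is a family $\psi'$ in the same space such that
\[
\hgt{\psi'}\le RA,\qquad \av{\psi-\psi'}\le RJ,\qquad \|\psi'\|_W\le n^3\|\psi\|_W\ \text{ for every test }W.
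\]
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of families that satisfy the first and third conclusions. It is convex and compact. For a density operator $\Theta$ on $\cH$, let
\[
g(\psi',\Theta)=\E_x\big\|\Theta^{1/2}\sigma^{-1/2}(\psi_x-\psi'_x)\big\|^2 .
\]
This is convex in $\psi'$ and linear in $\Theta$, and its maximum over $\Theta$ is $\av{\psi-\psi'}^2$. By the minimax theorem, it suffices to fix $\Theta$ and find $\psi'\in\mathcal K$ with $g(\psi',\Theta)\le R^2J^2$.

\smallskip\noindent\emph{An operator inequality.}
Let $W$ be a test with $|W|_\infty\le1$. Put $\Omega=A^2\E_xW_x+J^2I$ and $\tilde W_x=\Omega^{-1/2}W_x\Omega^{-1/2}$. Then $|\tilde W|_1\le A^{-2}$ and $|\tilde W|_\infty\le J^{-2}$, so $\|\psi\|_{\tilde W}\le2$. By \eqref{eq:equiv},
\begin{equation}\label{eq:op}
\E_x[T_x\otimes W_x]\preceq4R\cdot I\otimes\big(A^2\E_xW_x+J^2I\big).
\end{equation}

\smallskip\noindent\emph{Subspaces on which the weights are nearly constant.}
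Group the eigenvalues of $\sigma$ into the ranges $(2^{-i-1},2^{-i}]$. Let $\Pi_1,\dots,\Pi_u$ be the resulting spectral projections, so $u\le3rn+1\le n^2$. Set
\[
\Theta'=\sum_i\Pi_i\Theta\Pi_i+I/\dim\cH .
\]
This operator has trace $2$ and commutes with every $\Pi_i$. By pinching, $\Theta\preceq u\Theta'$. Its eigenvalues lie in at most $2rn+2\le n^2$ dyadic ranges. Splitting each $\Pi_i$ according to these ranges gives orthogonal projections $Q_1,\dots,Q_v$ with sum $I$, where $v\le n^4$. If $\theta_h$ is the largest eigenvalue of $\Theta'$ on the range of $Q_h$, then
\begin{equation}\label{eq:theta}
\Theta\preceq u\sum_h\theta_hQ_h,\qquad \sum_h\theta_h\Tr Q_h\le4 .
\end{equation}

Let $\lambda=8RA^2$. Let $P_{h,x}\preceq Q_h$ be the projection onto the eigenvectors of $Q_hT_xQ_h$ with eigenvalue greater than $\lambda$, and let $P_x=\sum_hP_{h,x}$. Define
\[
\psi'_x=\sigma^{1/2}(I-P_x)\sigma^{-1/2}\psi_x .
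\]

\smallskip\noindent\emph{The removed part is small.}
Fix $h$ and let $\xi=(Q_h\otimes I)\sum_i|i\ra|i\ra$. For all operators $T$ and $W$ we have $\la\xi|T\otimes W|\xi\ra=\Tr(Q_hTQ_hW^{\mathsf T})$. Evaluating \eqref{eq:op} on $\xi$, with $W_x=P_{h,x}^{\mathsf T}$, gives
\[
\E_x\Tr(T_xP_{h,x})\le4RA^2\,\E_x\Tr P_{h,x}+4RJ^2\Tr Q_h .
\]
Since $\lambda\Tr P_{h,x}\le\Tr(T_xP_{h,x})$, the first term on the right is at most half of the left side. So $\E_x\Tr(T_xP_{h,x})\le8RJ^2\Tr Q_h$. By \eqref{eq:theta},
\[
g(\psi',\Theta)=\E_x\Tr(\Theta P_xT_xP_x)\le u\sum_h\theta_h\,\E_x\Tr(T_xP_{h,x})\le32uRJ^2\le R^2J^2 .
\]

\smallskip\noindent\emph{The remaining part lies in $\mathcal K$.}
The likelihood operators of $\psi'$ are $T'_x=(I-P_x)T_x(I-P_x)$. The block $Q_hT'_xQ_h$ is $Q_hT_xQ_h$ with its eigenvalues above $\lambda$ set to zero. By pinching,
\[
T'_x\preceq v\lambda I\qquad\text{and}\qquad T'_x\preceq v\sum_hQ_hT_xQ_h .
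\]
The first bound gives $\hgt{\psi'}^2\le8vRA^2\le R^2A^2$.

For the second, let $\bar\sigma$ be $\sigma$ with each eigenvalue rounded up to the top of its range. It commutes with $\sigma$, and $\sigma\preceq\bar\sigma\preceq2\sigma$. Defining $\|\cdot\|_{\bar\sigma}$ by the same formula as $\|\cdot\|_\sigma$, we therefore have $\|S\|_\sigma\le\|S\|_{\bar\sigma}\le2\|S\|_\sigma$. Moreover, $\bar\sigma$ is scalar on the range of each $\Pi_i$, so it commutes with each $Q_h$. With $S=\E_x[T_x\otimes W_x]$, we conclude that
\[
\|\psi'\|_W^2\le v\Big\|\sum_hQ_hSQ_h\Big\|_{\bar\sigma}\le v\|S\|_{\bar\sigma}\le2v\|\psi\|_W^2\le n^6\|\psi\|_W^2 .\qedhere
\]
\end{proof}

\subsection{Scheduling the Truncations}\label{sec:schedule}

We truncate after every step. Truncations on longer time scales are rarer and cut to a lower height.

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
The \emph{level} of a time $1\le j<b^L$ is the largest $\ell$ such that $b^\ell$ divides $j$. It is less than $L$. Time $0$ has level $L$. Set
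\[
H_\ell=2R^{2(L-\ell)},\qquad e=2\eps H\Lambda=4\eps\Lambda^3,\qquad \kappa_\ell=R^{4(\ell+1)}e .
\]
Note that $H_\ell\le H$, that $\hgt{\psi^0}\le H_L$, and that $\kappa_\ell\le\kappa$ for $\ell<L$. We construct the families by induction on $j$, so that at a time $j\ge1$ of level $\ell$,
\begin{equation}\label{eq:ind}
\hgt{\psi^j}\le H_\ell,\qquad \av{\psi^j-V_j\psi^{j-1}}\le\kappa_\ell,\qquad \|\psi^j\|_W\le n^3\|V_j\psi^{j-1}\|_W\ \text{ for all }W .
\end{equation}

Let $j$ have level $\ell$, and let $i$ be the largest multiple of $b^{\ell+1}$ below $j$. The level of $i$ exceeds $\ell$, and all times strictly between $i$ and $j$ have level at most $\ell$. Fix a test $W$. By \eqref{eq:basic}, $\|\psi^i\|_W\le H_{\ell+1}|W|_1^{1/2}$. On the way from $\psi^i$ to $V_j\psi^{j-1}$, the progress towards $W$ changes in three ways.
\begin{enumerate}
\item Each of the at most $\Lambda$ steps adds at most $2\eps H|W|_\infty^{1/2}$, by Lemma~\ref{lem:step}.
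\item For each $m<\ell$ there are at most $b^{\ell+1-m}$ truncations of level $m$. Each adds at most $\kappa_m|W|_\infty^{1/2}$, by the second part of \eqref{eq:ind} and by \eqref{eq:basic}.
\item There are fewer than $b$ truncations of level $\ell$. Each multiplies the progress by at most $n^3$, by the third part of \eqref{eq:ind}.
\end{enumerate}
The multiplicative factors have product at most $n^{3b}\le R$. The additive terms sum to at most $|W|_\infty^{1/2}$ times
\[
e+\sum_{m<\ell}b^{\ell+1-m}\kappa_m\le R^{4\ell}e\Big(1+b^2\sum_{h\ge0}(b/R^4)^h\Big)\le(1+2b^2)R^{4\ell}e\le R^{4\ell+1}e .
\]
Hence $V_j\psi^{j-1}$ is $(RH_{\ell+1},\,R^{4\ell+2}e)$-spread. Let $\psi^j$ be the family given by Lemma~\ref{lem:trunc}. Its height is at most $R^2H_{\ell+1}=H_\ell$. It differs from $V_j\psi^{j-1}$ by a family of average size at most $R^{4\ell+3}e\le\kappa_\ell$. The third part of \eqref{eq:ind} is the last conclusion of that lemma.
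\end{proof}

\section{Learning Parities}\label{sec:parity}

Let $(f_x)_{x\in X}$ be $\{-1,1\}$-valued functions, and let $D_x$ be the distribution of $(a,f_x(a))$ for $a\sim P$. Let $D$ draw $a\sim P$ and an independent uniform label $y$. Then $D_x\le2D$ and, as observed in \cite{FGRVX},
\begin{equation}\label{eq:labels}
\hat D_x(a,y)=yf_x(a),\qquad \la\hat D_x,\hat D_{x'}\ra_D=\la f_x,f_{x'}\ra_P .
\end{equation}
In parity learning, $P$ is uniform on $\{0,1\}^n$, $f_x(a)=(-1)^{a\cdot x}$, and the goal is to output $x$.

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
Parities are orthonormal, so $\rho(\D,D)=2^{-n}$. Also $\eta=2^{-n}$. Corollary~\ref{cor:main} gives $qs=\Omega(n^2)$.

For the upper bound, in each pass the memory carries $\lceil2n/q\rceil$ more of the first $2n$ samples to the last position and leaves them in its notes. In the final pass that position solves the $2n$ linear equations and writes the solution to $M$. The equations have rank $n$ with probability at least $1-2^{-n}$. The memory used is $\lceil2n/q\rceil(n+1)=O(n^2/q)$.
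\end{proof}

\section{Applications to General Concept Classes}\label{sec:classes}

\subsection{Classes of Large SQ Dimension}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
Let the target be uniform among the functions $f_1,\dots,f_d$ that witness the SQ dimension. By \eqref{eq:labels}, $\rho(\D,D)\le2/d$, so we take $n=\log(d/2)$. Suppose that a hypothesis is valid for $m$ of the targets. It has correlation at least $d^{-1/4}$ with each of them. Applying Cauchy--Schwarz to their sum gives
\[
m^2d^{-1/2}\le m+m^2/d .
\]
For $d\ge4$ this implies $m\le2\sqrt d$. Thus $\eta\le2/\sqrt d\le2^{-n/4}$ for large $d$, and all three parts of Corollary~\ref{cor:main} apply.
\end{proof}

For example, the parities of exactly $w$ out of $N$ variables are orthonormal. For $w\le N/2$, learning them from $\mathrm{poly}(w\log(N/w))$ uniform examples therefore requires $qs=\Omega(w^2\log^2(N/w))$.

\subsection{Relationship to Two-Source Extractors}

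The papers \cite{GRT18,LRZ,LTWY} describe a learning problem by its sign matrix $(f_x(a))_{a,x}$. The point $a$ is uniform, and the goal is to output $x$. Call the matrix an \emph{$m$-extractor} if every submatrix with at least a $2^{-m}$ fraction of the rows and of the columns has average entry at most $2^{-m}$ in absolute value.

\begin{corollary}
If a $(q,s,t)$-algorithm with $t=\mathrm{poly}(m)$ solves the learning problem of an $m$-extractor with probability at least $2/3$, then $qs=\Omega(m^2)$.
\end{corollary}
\begin{proof}
Every rectangle contributes at most $2^{-m}$ in absolute value to the average of the whole matrix. This follows from the extractor property if both of its sides are large, and from its size otherwise. For fixed $a'$ and $x'$, the sign $f_{x'}(a)f_x(a')f_{x'}(a')$ is constant on each of four rectangles that partition the pairs $(a,x)$. Hence
\[
\rho(\D,D)^2\le\E_{x,x'}\la f_x,f_{x'}\ra^2=\E_{a',x'}\,\E_{a,x}\big[f_x(a)f_{x'}(a)f_x(a')f_{x'}(a')\big]\le4\cdot2^{-m}.
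\]
The diagonal terms show that $\eta=1/|X|\le\rho(\D,D)$. Now apply Corollary~\ref{cor:main} with $n=m/2-1$.
\end{proof}

For polynomially many samples, this raises the $\Omega(m)$ qubits of \cite{LRZ} to $\Omega(m^2)$ for every $m$-extractor. It also replaces the doubly exponential dependence on the number of passes in \cite{LTWY} by a linear one.

\begin{thebibliography}{99}
\bibitem{ABJT} A.~Anshu, M.~Berta, R.~Jain, and M.~Tomamichel. A minimax approach to one-shot entropy inequalities. \emph{J. Math. Phys.}, 60, 2019.
\bibitem{Beigi} S.~Beigi. Sandwiched R\'enyi divergence satisfies data processing inequality. \emph{J. Math. Phys.}, 54, 2013.
\bibitem{BBBV} C.~Bennett, E.~Bernstein, G.~Brassard, and U.~Vazirani. Strengths and weaknesses of quantum computing. \emph{SIAM J. Comput.}, 26(5), 1997.
\bibitem{BFJKMR} A.~Blum, M.~Furst, J.~Jackson, M.~Kearns, Y.~Mansour, and S.~Rudich. Weakly learning DNF and characterizing statistical query learning using Fourier analysis. In \emph{STOC}, 1994.
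\bibitem{BDJ} A.~Bouland, M.~Ding, and S.~Jain. Exponential quantum space advantage in random data streams. arXiv:2610.03645, 2026.
\bibitem{CDP} G.~Chiribella, G.~M.~D'Ariano, and P.~Perinotti. Theoretical framework for quantum networks. \emph{Phys. Rev. A}, 80, 2009.
\bibitem{DS} Y.~Dagan and O.~Shamir. Detecting correlations with little memory and communication. In \emph{COLT}, 2018.
\bibitem{FGRVX} V.~Feldman, E.~Grigorescu, L.~Reyzin, S.~Vempala, and Y.~Xiao. Statistical algorithms and a lower bound for detecting planted cliques. \emph{J. ACM}, 64(2), 2017.
\bibitem{FL} R.~Frank and E.~Lieb. Monotonicity of a relative R\'enyi entropy. \emph{J. Math. Phys.}, 54, 2013.
\bibitem{GRT18} S.~Garg, R.~Raz, and A.~Tal. Extractor-based time-space lower bounds for learning. In \emph{STOC}, 2018.
\bibitem{GRT19} S.~Garg, R.~Raz, and A.~Tal. Time-space lower bounds for two-pass learning. In \emph{CCC}, 2019.
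\bibitem{Hayashi} M.~Hayashi. Optimal sequence of quantum measurements in the sense of Stein's lemma in quantum hypothesis testing. \emph{J. Phys. A}, 35, 2002.
\bibitem{JRS} R.~Jain, J.~Radhakrishnan, and P.~Sen. A property of quantum relative entropy with an application to privacy in quantum communication. \emph{J. ACM}, 56(6), 2009.
\bibitem{LT} E.~Lieb and W.~Thirring. Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities. In \emph{Studies in Mathematical Physics}. Princeton University Press, 1976.
\bibitem{LRZ} Q.~Liu, R.~Raz, and W.~Zhan. Memory-sample lower bounds for learning with classical-quantum hybrid memory. In \emph{STOC}, 2023. arXiv:2303.00209.
\bibitem{LTWY} X.~Lyu, A.~Tal, H.~Wu, and J.~Yang. Tight time-space lower bounds for constant-pass learning. In \emph{FOCS}, 2023. arXiv:2310.08070.
\bibitem{Raz16} R.~Raz. Fast learning requires good memory: A time-space lower bound for parity learning. In \emph{FOCS}, 2016.
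\bibitem{Raz17} R.~Raz. A time-space lower bound for a large class of learning problems. In \emph{FOCS}, 2017.
\bibitem{Sion} M.~Sion. On general minimax theorems. \emph{Pacific J. Math.}, 8, 1958.
\bibitem{SVW} J.~Steinhardt, G.~Valiant, and S.~Wager. Memory, communication, and statistical queries. In \emph{COLT}, 2016.
\bibitem{Zhao} H.~Zhao, A.~Zlokapa, H.~Neven, R.~Babbush, J.~Preskill, J.~R.~McClean, and H.-Y.~Huang. Exponential quantum advantage in processing massive classical data. arXiv:2604.07639, 2026.
\end{thebibliography}
\end{document}
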